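# The Steinitz constant of $\ell_p^d$

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every zero-sum family in the unit ball of $\ell_p^d$, $2\le p\le\infty$, can be ordered so that all partial sums have norm $O\big(\sqrt{d\min\{p,\log 2d\}}\big)$, whatever the number of vectors. This determines the order of the Steinitz constant for every fixed $2<p<\infty$. For the maximum norm it lowers the best known bound from order $d$ to $O(\sqrt{d\log d})$. The proof is a pursuit construction, in which abundant vectors steer against the path traced by scarce ones.

## 1. The problem and the result

The *Steinitz constant* $S_p(d)$ is the least $S$ with the following property. Every finite family $V\subset\mathbb R^d$ with $\|v\|_p\le1$ for all $v\in V$ and $\sum_{v\in V}v=0$ has an ordering whose partial sums all have $\ell_p$-norm at most $S$. Repeated vectors are allowed.

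**Previous results.**

* Steinitz proved in 1913 that the constant is finite. Grinberg and Sevastyanov [GS] proved the bound $d$ for every norm. Sevastyanov improved it to $d-1+1/d$ for symmetric norms; see the history in [AH].
* For $p\ge2$ the standard lower bound has order $\sqrt d$, and $S_\infty(d)=O(\sqrt d)$ is a long-standing conjecture. Bárány [Bá] wrote that for the cube "there is no proof in sight even for the weaker $o(d)$ estimate". Eisenbrand and Weismantel [EW] call the range $p\ge2$ a wide open question.
* The case $p=2$ was settled in 2026 by OpenAI [O]: $S_2(d)=\Theta(\sqrt d)$. Comparison of norms then gives the right order $d^{1/p}$ for $p\le2$. For $p>2$ it gives only $O(d^{1-1/p})$, which is no improvement at $p=\infty$.
* There are also bounds that depend on the number $m$ of vectors. For $p=\infty$, Banaszczyk [Ba] obtained $O(\sqrt{d\log m})$. The signing theorem of Altschuler and Tikhomirov [AT] yields $O_\eta(\sqrt d)$ when $m\le\exp(c_\eta d/\log^{2+\eta}d)$. Neither bounds $S_\infty(d)$.

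To my knowledge, $O(d^{1-1/p})$ was the best known order for every $2<p\le\infty$.

**Theorem 1.** *There is an absolute constant $C$ such that, for all $d\ge1$ and $2\le p\le\infty$,*
$$\tfrac13\sqrt d\ \le\ S_p(d)\ \le\ C\sqrt{d\,\min\{p,\log 2d\}}.$$

The upper bound is new for $p>2$. It settles the order of growth in $d$ for all the remaining finite $p$:
$$S_p(d)=\Theta_p(\sqrt d)\qquad(2<p<\infty).$$
It also gives $S_\infty(d)=O(\sqrt{d\log 2d})$, which answers the $o(d)$ question and identifies the exponent $1/2$. I do not prove the conjectured bound $O(\sqrt d)$ at $p=\infty$; a factor $\sqrt{\log d}$ remains.

**The method.** The construction has an analogue in the work of Lifshits and Setterqvist [LS]. They accompany a rough path by a companion of minimal quadratic energy. They handle arbitrarily long time intervals by gluing strings with fixed ends, and they steer by *Markovian pursuit*, a rule that depends only on the current displacement.

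We split the family into groups of very different sizes and run all groups simultaneously during the time interval $[0,1]$. A large group makes many steps during one step of a smaller group, so it can act as a pursuer. At each of its knots it takes the offset that minimizes a potential plus a quadratic energy, given the current position of the slower groups. Consecutive knots are joined by orderings with fixed ends.

Minimality removes the first-order effect of the pursuer's own discreteness. The second-order effect has to be paid only in directions that faster groups cannot correct. A determinant count shows that there are $O(d)$ such directions in total.

## 2. Conventions and tools

Since $S_p(d)$ is nondecreasing in $d$, we may assume for the upper bound that $d$ exceeds a large absolute constant. If $p>\log d$, then $\|x\|_p\le\|x\|_{\log d}\le e\|x\|_p$. So we may also assume
$$2\le p\le\log d .$$
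All constants are absolute. Families are indexed, and $s(Y)$ denotes the sum of a family $Y$.

For a positive definite matrix $M$ put $|x|_M^2=x^{\mathsf T}M^{-1}x$. Then $vv^{\mathsf T}\preceq |v|_M^2M$, and
$$|x|_{M+M'}^2=\min\{|y|_M^2+|y'|_{M'}^2:\ y+y'=x\}.\tag{1}$$

Besides Gaussian concentration and hypercontractivity, we use three known theorems.

**(GS)** [GS] In any norm on $\mathbb R^d$, vectors $u_1,\dots,u_m$ of norm at most $a$ can be ordered so that $\|\sum_{i\le l}u_i-\frac lm\sum_{i\le m}u_i\|\le2da$ for all $l$.

**(B)** [Ba] Let $u_1,\dots,u_m$ have Euclidean norm at most $1/5$. Let $K$ be a symmetric convex body of standard Gaussian measure at least $1-1/(2m)$. Then there are signs for which all partial sums $\sum_{i\le l}\pm u_i$ lie in $K$.

**(E)** [O, Theorem 1.1] Every finite sequence in the Euclidean unit ball of $\mathbb R^k$ has signs for which all partial sums have norm at most $C_E\sqrt k$.

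Let $U,K\subset\mathbb R^d$ be symmetric convex sets, where $K$ is closed and has $0$ in its interior. We say that $K$ *balances* $U$ if every sequence of at most $d^{30}$ vectors from $U$ has signs for which all partial sums lie in $K$. The next lemma records the standard arguments of Lovász–Spencer–Vesztergombi [LSV] and Chobanyan [C].

**Lemma 2.** *Suppose $K$ balances $U$, and let $u_1,\dots,u_m\in U$ with $m\le d^{30}$.*

*(a) For every $y\in[0,1]^m$ there is $z\in\{0,1\}^m$ with $\sum(z_i-y_i)u_i\in K$.*

*(b) The vectors can be ordered so that $\sum_{i\le l}u_i-\frac lm\sum_{i\le m}u_i\in2K$ for all $l$.*

*Proof.* (a) Suppose $y\in2^{-j}\mathbb Z^m$ with $j\ge1$. Sign the vectors for which $2^jy_i$ is odd, and change those $y_i$ by $\pm2^{-j}$ accordingly. The new point lies in $2^{-j+1}\mathbb Z^m\cap[0,1]^m$, and the error lies in $2^{-j}K$. Iterate and add the errors. General $y$ follows because $K$ is closed.

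(b) Let $\bar u$ be the mean. The vectors $(u_i-\bar u)/2$ lie in $U$ and sum to zero. Order them so as to minimize the largest $K$-gauge $E$ of a partial sum $A_l$. Choose signs whose signed partial sums $B_l$ lie in $K$. Now list the positively signed vectors in order, followed by the negatively signed ones in reverse order. Each new partial sum has the form $(A_l+B_l)/2$ or $-(A_l-B_l)/2$. Hence $E\le(E+1)/2$, so $E\le1$. ∎

## 3. The potential and a local estimate

Put $b=4\max\{13,2C_E\}$ and
$$R=400\,b\sqrt{pd},\qquad F(x)=\big(R^p+\|x\|_p^p\big)^{2/p}.$$
The function $F$ is even, convex and $C^2$. It satisfies $F(x)\ge\|x\|_p^2$, and $\sqrt F$ is $1$-Lipschitz for $\|\cdot\|_p$. Differentiating twice and dropping a negative semidefinite rank-one term gives
$$\nabla^2F(x)\preceq2p\,\operatorname{diag}\Big(\big(|x_c|/\sqrt{F(x)}\big)^{p-2}\Big).\tag{2}$$
We need three further inequalities. First, (2) and Hölder's inequality give
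$$F(x+y)\le F(x)+\langle\nabla F(x),y\rangle+p\|y\|_p^2.\tag{3}$$

Second, for a vector $z$ with positive entries put $\omega(z)_c=(z_c/\|z\|_p)^{p-2}$. Hölder's inequality gives $\sum_c\omega(z)_cu_c^2\le\|u\|_p^2$ for all $u$. Write $|x|$ for the vector of absolute values. If $a$ has positive entries and $|y_c|\le a_c$ for all $c$, then
$$\big\||x|+a\big\|_p\le\|x+y\|_p+2\|a\|_p\le(1+2\|a\|_p/R)\sqrt{F(x+y)}.$$
Together with (2), this gives
$$\nabla^2F(x+y)\preceq2p\,e^{2p\|a\|_p/R}\operatorname{diag}\omega(|x|+a).\tag{4}$$

Third, let $X$ be a centered Gaussian vector whose coordinates have standard deviations $\sigma_c$. Hypercontractivity gives $\mathbb E|x_c+X_c|^p\le(x_c^2+p\sigma_c^2)^{p/2}$. By Jensen's inequality and the triangle inequality in $\ell_{p/2}$,
$$\mathbb EF(x+X)\le F(x)+p\|\sigma\|_p^2.\tag{5}$$

The next lemma says that if errors in a subspace of codimension $k$ can be corrected, then signing costs $O(pk)$ at second order.

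**Lemma 3.** *Let $B$ be positive definite, and let $N\subset\mathbb R^d$ be a subspace of codimension at most $k$, where $1\le k\le d$. Put $U=\{v:\|v\|_p\le1,\ |v|_B\le d\}$. To each $x\in\mathbb R^d$ one can assign a linear map $P_x$ and a closed symmetric convex neighborhood $K_x$ of $0$ such that:*

1. *For all $y$, we have $y-P_xy\in N$ and $|y-P_xy|_B^2\le2d^2\|y\|_p^2+|y|_B^2$.*
2. *For all $\zeta\in4K_x$, we have $F(x+P_x\zeta)+F(x-P_x\zeta)-2F(x)\le33b^2pk$.*
3. *For all $x,x'$, the set $K_x\cap K_{x'}$ balances $U$.*

*Proof.* Call $k$ *small* if $k\le d^{1/3}$ and *large* otherwise. Put $\lambda=2\sqrt k$ for small $k$ and $\lambda=10\sqrt{\log d}$ for large $k$.

*Step 1: a Euclidean structure adapted to $x$.* We use a variant of Lewis's change of density [L]. The set
$$\mathcal W=\Big\{w\in[0,\infty)^d:\ \sum_cw_cu_c^2\le2\|u\|_p^2\text{ for all }u\Big\}$$
is compact and convex. For $w\in\mathcal W$ define a Euclidean norm by
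$$[y]^2=\sum_cw_cy_c^2+d^{-2}|y|_B^2 .$$
With respect to this norm, let $H$ be the orthogonal complement of $N$ and let $X$ be a standard Gaussian vector in $H$. Let $\sigma_c$ be the standard deviation of $X_c$, and put $\tau_c=\sigma_c+d^{-1/p}$. The vector $\tau$ depends continuously on $w$. By Brouwer's theorem we can choose $w\in\mathcal W$ with
$$w=\omega(\tau)+\omega(|x|+b\lambda\tau).$$

Let $P_x$ be the orthogonal projection onto $H$. Assertion 1 follows from $[y-P_xy]\le[y]$. We also have $[P_xv]^2\le3$ for $v\in U$, and $|g_c|\le\sigma_c[g]$ for $g\in H$. Since $\sum_c w_c\sigma_c^2\le\mathbb E[X]^2\le k$,
$$\|\tau\|_p^2=\sum_c\omega(\tau)_c\tau_c^2\le2k+2\le4k.\tag{6}$$

*Step 2: the body.* For $g\in H$ put
$$f(g)=F(x+bg)+F(x-bg)-2F(x).$$
This function is convex, even and nonnegative, with $f(0)=0$ and $\nabla f(0)=0$. Define
$$\Lambda=\{g\in H:[g]\le2\sqrt k,\ |g_c|\le\lambda\tau_c\text{ for all }c\},$$
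$$\Lambda_x=\{g\in\Lambda:f(g)\le33b^2pk\},\qquad K_x=P_x^{-1}\big(\tfrac b4\Lambda_x\big).$$
Assertion 2 holds by definition.

Apply (4) with $a=b\lambda\tau$ and use (6). On $\Lambda$, the Hessian of $f$ with respect to $[\,\cdot\,]$ has norm at most
$$4b^2p\,e^\eta,\qquad\text{where }\ \eta=\frac{\lambda}{100}\sqrt{pk/d}.\tag{7}$$

To prove assertion 3, let $H'$ be the space attached to $x'$. For $v\in U$, the vector $(P_xv,P_{x'}v)\in H\oplus H'$ has norm at most $\sqrt6$. We must sign a sequence of such vectors so that all partial sums lie in $\frac b4(\Lambda_x\times\Lambda_{x'})$.

*Step 3: small $k$.* Here $\eta\le1$, and $\Lambda$ is the whole ball of radius $2\sqrt k$ in $H$. By (7), $f\le8e\,b^2pk$ on $\Lambda$, so $\Lambda_x=\Lambda$. The same holds for $x'$. By (E) there are signs for which all partial sums have norm at most $C_E\sqrt{12k}\le\frac b4\cdot2\sqrt k$, as required.

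*Step 4: large $k$.* Here $e^\eta\le d^{1/10}$. By (7), $f$ is Lipschitz on the convex set $\Lambda$ with constant $8b^2p\,d^{1/10}\sqrt k$. Gaussian tail bounds give
$$\mathbb P(X\notin\Lambda)\le e^{-k/2}+2d^{-49}.$$
By (5) and (6), $\mathbb Ef(X)\le8b^2pk$. Markov's inequality shows that $\{g\in\Lambda:f(g)\le32b^2pk\}$ has Gaussian measure at least $1/2$. By Gaussian isoperimetry, $X$ is within distance $10\sqrt{\log d}$ of this set with probability at least $1-d^{-50}$. If in addition $X\in\Lambda$, then
$$f(X)\le32b^2pk+80b^2p\,d^{1/10}\sqrt{k\log d}\le33b^2pk,$$
because $\sqrt k>d^{1/6}$.

Thus $\Lambda_x$ has Gaussian measure at least $1-d^{-40}$, and $\Lambda_x\times\Lambda_{x'}$ has measure at least $1-2d^{-40}$. Since $b/4\ge5\sqrt6$, theorem (B) supplies the signs. ∎

**Corollary 4.** *Any $m\le d^{30}$ vectors $u_i$ in the unit ball of $\ell_p^d$ can be ordered so that $\|\sum_{i\le l}u_i-\frac lm\sum_{i\le m}u_i\|_p\le C\sqrt{pd}$ for all $l$.*

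*Proof.* In Lemma 3 take $B=I$, $N=\{0\}$, $k=d$ and $x=0$. Then $U$ is the unit ball of $\ell_p^d$ and $P_0=I$. Assertion 2 gives $2\|\zeta\|_p^2\le2R^2+33b^2pd$ on $4K_0$. Apply Lemma 2(b). ∎

## 4. Groups that can be steered

Fix a finite family $V$ in the unit ball of $\ell_p^d$, and put $\varepsilon=d^{-24}$. For a subfamily $S$ of $2d$ vectors let
$$M_S=\varepsilon^2I+\sum_{v\in S}vv^{\mathsf T}.$$
Since $\|v\|_2^2\le d$, we have $\varepsilon^2I\preceq M_S\preceq3d^2I$.

Repeatedly remove from $V$ a subfamily $S$ of $2d$ vectors that maximizes $\det M_S$ among the remaining vectors. Stop when fewer than $2d$ remain. Call the removed subfamilies *packets*. Their determinants are nonincreasing and lie in $[d^{-48d},d^{3d}]$.

A *run* is the union of all packets whose determinants lie in one interval $[d^j,d^{j+1})$, $j\in\mathbb Z$. We consider only nonempty runs. There are at most $52d$ of them, however large $V$ is. For a run $\rho$, let $M_\rho$ be the matrix of its first packet.

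**Lemma 5.** *Let $S$ be a packet of the run $\rho$. Then $|v|_{M_S}^2\le2d$ for all $v\in\rho$, and $|x|_{M_S}\le3d\,|x|_{M_\rho}$ for all $x\in\mathbb R^d$.*

*Proof.* For $v\in S$ we have $|v|_{M_S}\le1$. For $v\in\rho\setminus S$ put $M=M_S+vv^{\mathsf T}$. Then $\sum_{u\in S\cup\{v\}}|u|_M^2\le d$, so one of these $2d+1$ vectors has $|u|_M^2\le1/2$. Deleting it leaves a family $S'\subset\rho$ of $2d$ vectors with
$$\det M_{S'}\ge\tfrac12\det M=\tfrac12(1+|v|_{M_S}^2)\det M_S .$$
The family $S'$ was available when the first packet of $\rho$ was chosen. Hence $\det M_{S'}\le\det M_\rho<d\det M_S$, which proves the first claim.

It follows that $M_\rho\preceq(1+4d^2)M_S$, which proves the second. ∎

The *group of exponent $g$*, for an integer $g\ge0$, is the union $G$ of all runs whose number of packets lies in $[d^g,d^{g+1})$. For a nonempty group put $\Gamma=\sum_{\rho\subset G}M_\rho$. Then
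$$|G|\le104\,d^{g+3},\qquad |v|_\Gamma\le\sqrt{2d}\quad(v\in G).\tag{8}$$
Write $\langle G\rangle$ for the convex hull of $G\cup(-G)$. The next lemma steers a group through prescribed offsets from uniform motion.

**Lemma 6.** *Let $r\ge d^7$ and $T\ge1$ be integers. Let $Y\subset G$ contain at least $m\ge2rT$ whole packets from each run of $G$. Let $o_0,\dots,o_T$ satisfy $o_0=o_T=0$ and $|o_i|_\Gamma\le r/d^2$. Let each of $K_0,\dots,K_T$ balance a set containing $G$.*

*Then there are $\varnothing=Y_0\subset Y_1\subset\dots\subset Y_T=Y$ with*
$$s(Y_i)=\tfrac iT\,s(Y)+o_i+e_i+\delta_i,\qquad e_i\in K_i\cap d\langle G\rangle,\quad\|\delta_i\|_2\le d^2\varepsilon r.$$
*Each $Y_{i+1}\setminus Y_i$ has at most $4|Y|/T$ vectors and contains at least $\lfloor m/T\rfloor-2r$ whole packets from each run of $G$.*

*Proof.* Let $m_\rho\ge m$ be the number of packets of $\rho$ contained in $Y$. Their sums have $\Gamma$-norm at most $d^2$ by (8). Order these packets by applying (GS) to their sums in the $\Gamma$-norm. Order the remaining $m_0$ vectors of $Y$ by (GS) as well.

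Put $l_{\rho,i}=\lfloor im_\rho/T\rfloor$. For fixed $\rho$, consecutive values differ by at least $\lfloor m/T\rfloor\ge2r$. Fix $0<i<T$ and assign weights to the vectors of $Y$ as follows.

* In each run $\rho$, the first $l_{\rho,i}-r$ packets get weight $1$. The next $2r$ packets, called the *$i$-th window*, get weight $1/2$. The others get weight $0$.
* Of the remaining $m_0$ vectors, the first $\lfloor im_0/T\rfloor$ get weight $1$ and the others get weight $0$.

The contribution of a run is the average of two prefix sums of its packets. It therefore differs from $i/T$ times the sum of its $m_\rho$ packets by at most $3d^3$ in $\Gamma$-norm. The same bound holds for the remaining vectors. So the weighted sum differs from $\frac iTs(Y)$ by at most $(52d+1)3d^3\le d^5$. To reach $\frac iTs(Y)+o_i$ we must add a vector $q$ with $|q|_\Gamma\le2r/d^2$.

By (1), write $q=\sum_\rho q_\rho$ with $|q_\rho|_{M_\rho}\le2r/d^2$. For a packet $S$ in the $i$-th window of $\rho$, put $\theta=M_S^{-1}q_\rho$. By Lemma 5,
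$$q_\rho=\sum_{v\in S}\langle v,\theta\rangle v+\varepsilon^2\theta,\qquad \sum_{v\in S}\langle v,\theta\rangle^2+\varepsilon^2\|\theta\|_2^2=|q_\rho|_{M_S}^2\le r^2 .$$
Add $\langle v,\theta\rangle/(2r)$ to the weight of each $v\in S$, and do this for every packet in the $i$-th windows. All weights stay in $[0,1]$. The weighted sum increases by $q$, up to a Euclidean error of at most $\varepsilon r$ per run. The total of these errors is $\delta_i$.

While more than $d$ weights are fractional, move them along a linear dependence until one becomes integral. This preserves the weighted sum. Round the last fractional weights by Lemma 2(a), with error $e_i\in K_i\cap d\langle G\rangle$. Let $Y_i$ consist of the vectors of weight $1$. For $i\in\{0,T\}$ take $e_i=\delta_i=0$.

Only weights in the $i$-th windows were changed, and windows for different $i$ are disjoint. Hence the $Y_i$ are nested. From the run $\rho$, the difference $Y_{i+1}\setminus Y_i$ contains at least $\lfloor m/T\rfloor-2r$ whole packets, and it meets at most $m_\rho/T+1+2r\le3m_\rho/T$ of the ordered packets. It contains at most $m_0/T+1$ other vectors. Its size is thus at most $3|Y|/T+1\le4|Y|/T$. ∎

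## 5. The pursuit

Fix a residue class modulo $24$. Let $G_1,\dots,G_L$ be the nonempty groups whose exponents $24\le g_1<\dots<g_L$ lie in this class, and let $\Gamma_1,\dots,\Gamma_L$ be their matrices. Then $L\le52d$ and $g_n\ge g_{n-1}+24$.

For $0\le n\le L$ define
$$A_n=\varepsilon^2I+\sum_{j>n}\Gamma_j,\qquad \Phi_n(z)=\min_{o\in\mathbb R^d}\Big(F(z+o)+d^{-32}|o|_{A_n}^2\Big).$$
Thus $\Phi_n(z)$ is the potential after the groups faster than $G_n$ have responded optimally to $z$, plus the energy of that response. It is convex, and $\sqrt{\Phi_n}$ is $1$-Lipschitz for $\|\cdot\|_p$.

**Counting directions.** Put
$$\kappa_n=\log_d\frac{\det A_{n-1}}{\det A_n},\qquad k_n=\min\{d,\,1+\lfloor\kappa_n\rfloor\}.$$
Since $A_L=d^{-48}I$ and $A_0\preceq d^4I$, the $\kappa_n$ sum to at most $52d$. Hence
$$\sum_nk_n\le104\,d.\tag{9}$$

Choose linear coordinates in which $A_n=I$ and $A_{n-1}$ is diagonal. The diagonal entries are at least $1$, and at most $\kappa_n$ of them exceed $d$. The other coordinate directions span a subspace $N_n$ of codimension at most $k_n$, on which
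$$|y|_{A_n}^2\le d\,|y|_{A_{n-1}}^2.\tag{10}$$
At stage $n$ we use Lemma 3 with $B=A_{n-1}$, $N=N_n$ and $k=k_n$. By (8), its set $U$ contains $G_n$.

**Lemma 7 (the pursuit rule).** *To each $z$ with $\Phi_{n-1}(z)\le d^2$ one can assign an offset $o(z)$ and one of the bodies of Lemma 3, denoted $K(z)$, with the following properties. We have $o(0)=0$ and $|o(z)|_{\Gamma_n}\le d^{17}$. Moreover,*
$$\Phi_n\big(z+o(z)+\zeta+\delta\big)\le\Phi_{n-1}(z)+33b^2pk_n+2$$
*whenever $\zeta\in4K(z)\cap2d^{12}\langle G_n\rangle$ and $\|\delta\|_2\le d^{-2}$.*

*Proof.* Let $(o,o')$ minimize
$$\Psi(o,o')=F(z+o+o')+d^{-32}\big(|o|_{\Gamma_n}^2+|o'|_{A_n}^2\big).$$
By (1), the minimum equals $\Phi_{n-1}(z)$, so $|o|_{\Gamma_n}\le d^{17}$. If $z=0$, the minimizer is $(0,0)$. Put $o(z)=o$, $x=z+o+o'$ and $K(z)=K_x$.

Define
$$h(\zeta)=\Psi\big(o+\zeta,\ o'-(\zeta-P_x\zeta)\big).$$
The definition of $\Phi_n$ gives $\Phi_n(z+o+\zeta)\le h(\zeta)$. Minimality gives $h(-\zeta)\ge h(0)=\Phi_{n-1}(z)$. Therefore
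$$\begin{aligned}\Phi_n(z+o+\zeta)-\Phi_{n-1}(z)&\le h(\zeta)+h(-\zeta)-2h(0)\\&=F(x+P_x\zeta)+F(x-P_x\zeta)-2F(x)\\&\qquad+2d^{-32}\big(|\zeta|_{\Gamma_n}^2+|\zeta-P_x\zeta|_{A_n}^2\big).\end{aligned}$$

By Lemma 3(2), the terms involving $F$ contribute at most $33b^2pk_n$. By (8), each of $\|\zeta\|_p$, $|\zeta|_{\Gamma_n}$ and $|\zeta|_{A_{n-1}}$ is at most $d^{13}$. Lemma 3(1) and (10) then give $|\zeta-P_x\zeta|_{A_n}^2\le3d^{29}$. So the energy terms contribute at most $1$.

In particular $\Phi_n(z+o+\zeta)\le2d^2$. Since $\sqrt{\Phi_n}$ is $1$-Lipschitz and $\|\delta\|_p\le d^{-2}$, adding $\delta$ costs at most $1$ more. ∎

A *schedule* for $G_n$ divides $[0,1]$ into $d^{g_n+4}$ equal slots and puts the vectors of $G_n$ into distinct slots. For a scheduled vector $v$, let $\theta_v(t)$ be $0$ before its slot, $1$ after it, and linear across it. Put
$$Z_n(t)=\sum_{v\in G_1\cup\dots\cup G_n}(\theta_v(t)-t)\,v .$$
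Then $Z_n(0)=Z_n(1)=0$.

**Proposition 8.** *The groups can be scheduled so that $\|Z_L(t)\|_p\le C\sqrt{pd}$ for all $t\in[0,1]$.*

*Proof.* Put
$$\beta_n=R^2+\sum_{j\le n}(33b^2pk_j+2).$$
By (9), $\beta_n\le Cpd\le d^2$. We choose the schedules inductively so that
$$\Phi_n(Z_n(t))\le\beta_n\qquad(0\le t\le1).\tag{11}$$
For $n=0$ this holds because $Z_0=0$ and $\Phi_0(0)=R^2$. Assume it holds for $n-1$, and write $G=G_n$ and $g=g_n$.

*Choosing the knots.* Put $T=d^{g-20}$ and $z_i=Z_{n-1}(i/T)$. Since $g-20\ge g_j+4$ for $j<n$, the path $Z_{n-1}$ is affine on each interval $[i/T,(i+1)/T]$.

Apply Lemma 6 with $Y=G$, $m=d^g$, $r=d^{19}$, $o_i=o(z_i)$ and $K_i=K(z_i)$. We obtain a chain $(Y_i)$ with
$$s(Y_i)=\tfrac iTs(G)+o(z_i)+e_i+\delta_i,\qquad e_i\in K(z_i)\cap d\langle G\rangle,\quad\|\delta_i\|_2\le d^{-3}.\tag{12}$$

*Joining two knots.* Fix $i$, and put $Y=Y_{i+1}\setminus Y_i$ and $K=K(z_i)\cap K(z_{i+1})$. By Lemma 3(3), $K$ balances $U$. The family $Y$ contains at least $d^{20}-2d^{19}\ge2d^{19}$ whole packets from each run of $G$.

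Apply Lemma 6 again, now to $Y$, with $r=d^7$, with $d^{12}$ in place of $T$, with zero offsets, and with all bodies equal to $K$. This cuts $Y$ into $d^{12}$ consecutive pieces. By (8), each piece has at most
$$\frac{16|G|}{T\,d^{12}}\le1664\,d^{11}\le d^{12}$$
vectors. Pad each piece with zero vectors to length $d^{12}$ and order it by Lemma 2(b). Place the pieces one after another in the $d^{24}$ slots of $[i/T,(i+1)/T]$, leaving the padded slots empty.

Let $t=(i+\alpha)/T$ with $0\le\alpha\le1$. Then
$$\sum_{v\in Y}\theta_v(t)v=\alpha\,s(Y)+\xi+\delta',\qquad\xi\in3K\cap(d^{12}+d)\langle G\rangle,\quad\|\delta'\|_2\le d^{-3}.\tag{13}$$
Indeed, the deviation from $\alpha s(Y)$ has two parts. One is a convex combination of the errors of Lemma 6 at the two ends of the current piece. The other is the deviation inside that piece, which lies in $2K\cap d^{12}\langle G\rangle$.

*Gluing.* For $j\in\{i,i+1\}$ put
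$$q_j=z_j+o(z_j)+(e_j+\xi)+(\delta_j+\delta').$$
Equations (12) and (13) give $Z_n(t)=(1-\alpha)q_i+\alpha q_{i+1}$. We have $e_j+\xi\in4K(z_j)\cap2d^{12}\langle G\rangle$ and $\|\delta_j+\delta'\|_2\le d^{-2}$. So Lemma 7 gives $\Phi_n(q_j)\le\beta_n$ for both values of $j$. Convexity of $\Phi_n$ proves (11).

Finally, $A_L=\varepsilon^2I$. By (11), for each $t$ there is an $o$ with $\|o\|_2\le\varepsilon d^{17}\le1$ and $F(Z_L(t)+o)\le\beta_L$. Hence $\|Z_L(t)\|_p\le\sqrt{\beta_L}+1$. ∎

## 6. Proof of Theorem 1

In a schedule, each vector is added gradually. We first replace this by addition at a single instant.

**Lemma 9.** *There are times $t_v\in[0,1]$, each an endpoint of the slot of $v$, such that*
$$\Big\|\sum_{v\in G_1\cup\dots\cup G_L}\big(\mathbf 1_{\{t_v\le t\}}-t\big)v\Big\|_p\le C\sqrt{pd}\qquad(0\le t\le1).$$

*Proof.* Put
$$D_n(t)=\sum_{v\in G_1\cup\dots\cup G_n}\big(\mathbf 1_{\{t_v\le t\}}-\theta_v(t)\big)v .$$
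We choose the times group by group so that, for all $t$,
$$\sqrt{F(D_n(t))}\le\sqrt{R^2+pn}+n/d.\tag{14}$$
This holds for $n=0$, and it always holds at $t=1$, where $D_n=0$. Note that the summand of $v$ vanishes outside its half-open slot.

A slot $[t_0,t_1)$ of $G_n$ lies inside one slot of each earlier group. For $t$ in this slot, therefore,
$$\|D_{n-1}(t)-D_{n-1}(t_0)\|_p\le\sum_{j<n}d^{g_j-g_n}\le1/d .$$
If the slot is empty, then $D_n=D_{n-1}$ on it. If it holds $v$, put $x=D_{n-1}(t_0)$. Choose $t_v=t_0$ when $\langle\nabla F(x),v\rangle\le0$, and $t_v=t_1$ otherwise.

On the slot, the summand of $v$ is then $c(t)v$, where $|c(t)|\le1$ and $c(t)\langle\nabla F(x),v\rangle\le0$. By (3) and the Lipschitz property,
$$\sqrt{F(D_n(t))}\le\sqrt{F(x)+p}+1/d,$$
which proves (14). Since $L\le52d$, we get $\|D_L(t)\|_p\le C\sqrt{pd}$. The sum in the statement is $Z_L(t)+D_L(t)$, so Proposition 8 completes the proof. ∎

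**The upper bound.** Suppose $s(V)=0$. Apply Lemma 9 to each of the $24$ residue classes.

The vectors not yet covered are those in no packet and those in groups of exponent less than $24$. Their number $m$ is at most $2d+104d^{26}\le d^{30}$. Order them by Corollary 4 and give the $l$-th one the time $l/m$. They then satisfy an estimate of the same form as in Lemma 9.

Adding these $25$ estimates and using $s(V)=0$ gives
$$\Big\|\sum_{v:\ t_v\le t}v\Big\|_p\le C\sqrt{pd}\qquad(0\le t\le1).\tag{15}$$

Order $V$ by increasing $t_v$. At most two vectors from each scheduled group share a time, so at most $104d+1$ vectors share a time in all. Order each such tied family by Corollary 4. Every partial sum is then within $C\sqrt{pd}$ of a segment whose endpoints are zero or sums bounded in (15). Hence $S_p(d)\le C\sqrt{pd}$ for $2\le p\le\log d$. The reductions of Section 2 give the upper bound in general.

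**The lower bound.** We include the standard example. The case $d=1$ is trivial. For $d\ge2$, let $m$ be a power of $2$ with $d/2<m\le d$. Let $h_1,\dots,h_m$ be the columns of a Hadamard matrix whose first row consists of ones. Replace the first coordinate of each $h_j$ by $0$ and multiply by $m^{-1/p}$.

The resulting vectors lie in the unit ball of $\ell_p^m$ and sum to zero. By orthogonality, the sum of any $m/2$ of them has Euclidean norm $m^{1-1/p}/2$. Its $\ell_p$-norm is therefore at least $\sqrt m/2\ge\sqrt d/3$. ∎

**Remark.** The recent theorem (E) is used only in Step 3 of Lemma 3. For $k\ge\log d$, theorem (B) applied to a Euclidean ball gives the same estimate for sequences of length at most $d^{30}$. Replacing $k_n$ by $\max\{k_n,\lceil\log d\rceil\}$ changes (9) to $O(d\log d)$ and leaves the rest of the proof intact. So even without (E), the argument proves $S_\infty(d)=O(\sqrt d\,\log 2d)$.
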